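\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ee}{\mathbf e}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The moduli space of one-resonant biholomorphisms near a fixed point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the holomorphic conjugacy classes of 1-resonant germs of biholomorphisms of $(\C^n,0)$ in a formal class satisfying a positivity condition. The eigenvalues may have any modulus, so the Stokes directions may be dense. We attach to each germ a countable family of complex numbers and prove that it is a complete invariant, with no small divisors condition. Under Brjuno's condition, the families that occur are exactly those satisfying an explicit growth estimate. In dimension two, Brjuno's condition is optimal for this description, and positivity is automatic when an eigenvalue lies off the unit circle. In particular, resonant saddles of finite type are classified by arbitrary functions of exponential growth on a lattice.
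\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a germ of biholomorphism of $(\C^n,0)$ whose linear part has eigenvalues $\lambda=(\lambda_1,\dots,\lambda_n)$. We consider the case where all resonances $\lambda^Q=\lambda_i$ follow from one relation $\lambda^\beta=1$, $\beta\in\N^n$. Unless the monomial $u=z^\beta$ is preserved by the Poincar\'e--Dulac normal form, $F$ is formally conjugate to a convergent model $N$, which acts on $u$ as a parabolic germ $u-u^{k+1}/k+\cdots$. The conjugacy usually diverges. To classify the germs in the formal class of $N$, one has to find invariants that decide holomorphic conjugacy, and then to say which values they take.

In dimension one, both questions are answered by the theorem of \'Ecalle and Voronin \cite{E1,Vo,Ma}. Martinet and Ramis answered them for saddle-nodes and resonant saddles of planar foliations \cite{MR1,MR2}. Stolovitch extended their theory to 1-resonant vector fields in any dimension, under Brjuno's condition and restrictions on the position of the eigenvalues \cite{St96}; see also \cite{BS,Bi}. For maps, Shaikhullina and Voronin treated the semi-hyperbolic germs of $\C^2$ of the simplest formal type \cite{SV,Sh}.

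Our starting point is the work of Chatal and Stolovitch \cite{CS}. They assume that the eigenvalues lie on the unit circle, that they are Diophantine, and that $N$ satisfies a positivity condition. They normalize $F$ on $2k$ sectorial domains and show that the resulting cocycle determines the holomorphic class. They do not determine which cocycles occur.

Two phenomena stand in the way of a general theory. The Stokes phenomenon is carried by exponentials of the type $e^{-\omega/u^k}$, where $\omega$ is a logarithm of some $\lambda^Q/\lambda_i$. First, these frequencies may accumulate at $0$, and the hyperplanes of $\{u=0\}$ then need not correspond to analytic invariant hypersurfaces. Second, their arguments may be dense. This already happens for a saddle with eigenvalues $\frac12$ and $2$, for which every sector contains Stokes directions.

We keep a positivity condition, which is that of \cite{CS} when $|\lambda_i|=1$ for all $i$, and we remove the two other assumptions. We construct a complete system of numerical invariants for all eigenvalues, including Liouville ones (Theorem \ref{classif}). Under Brjuno's condition we identify the moduli space with an explicit space of sequences, up to the action of an $n$-dimensional group (Theorem \ref{moduli}). This settles both questions for all resonant saddles and all 1-resonant semi-hyperbolic germs of finite type in $\C^2$ (Corollary \ref{dim2}).

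The method has two features. We solve the conjugacy equation separately along each curve of a foliation of a half-plane in the variable $u^{-k}$. The solution operator is bounded uniformly in the frequency, so no divisor appears, and we obtain a canonical normalization for every non-Stokes direction. We also work on a thin Reinhardt domain that stays away from $\{u=0\}$. A conjugacy defined there extends to a neighborhood of $0$, because its Laurent series is a Taylor series.

Several ingredients come from elsewhere. \'Ecalle's bridge equation attaches to a resonant germ invariants indexed by the same frequencies, and their completeness and synthesis are discussed in \cite{E1,E2}; we make no use of resurgence. Thin domains like ours are the basins of Bracci and Zaitsev \cite{BZ}, on which Fatou coordinates were constructed in \cite{BRS,Re}. Positivity modulo the vector of eigenvalues appears in \cite{St96}. Attaching a half-plane to each non-Stokes ray, and grouping a dense set of Stokes factors by convex sectors, are ideas from the theory of wall-crossing \cite{Br,KS}. The use of almost complex structures for realization is due to Malgrange \cite{Ma}.

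\section{Main results}

We denote by $E_1,\dots,E_n$ the canonical basis of $\C^n$.

\begin{defi}
We say that $\lambda\in(\C^*)^n$ is \emph{1-resonant} with respect to $\beta\in\N^n\setminus\{0\}$ if, for $Q\in\N^n\setminus\{0\}$, one has $\lambda^Q=\lambda_i$ exactly when $Q\in E_i+\N\beta$. We say that $\lambda$ satisfies \emph{Brjuno's condition} if
\[
\sum_{j\ge1}2^{-j}\log\frac1{\varpi(2^j)}<\infty,
\]
where $\varpi(l)$ is the smallest of $1$ and the nonzero numbers $|\lambda^Q-\lambda_i|$, $2\le|Q|\le l$.
\end{defi}

We fix a 1-resonant $\lambda$ and number the coordinates so that $\beta_i>0$ exactly for $i\le m$. We put $u=z^\beta$, $\Lambda=\operatorname{diag}(\lambda_i)$ and $\ell_i=\log|\lambda_i|$, so that $\la\beta,\ell\ra=0$. A germ with eigenvalues $\lambda$ is \emph{of finite type} if $u$ is not invariant under its Poincar\'e--Dulac normal form. It is then formally conjugate (Lemma \ref{formal}) to
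\begin{equation}\label{nf}
N=\Lambda\circ\exp X,\qquad X=\frac1{1+au^k}\sum_{i=1}^np_i(u)\,z_i\frac{\partial}{\partial z_i},\qquad \la\beta,p(u)\ra=-\frac{u^k}k,
\end{equation}
where $k\ge1$, $a\in\C$, and the $p_i$ are polynomials of degree $\le k$ vanishing at $0$. Throughout the article we assume that
\begin{equation}\label{H}\tag{$H$}
p_i(u)=\ell_iP(u)-\alpha_iu^k\quad\text{with}\quad\nu_i:=\Re\alpha_i>0,\qquad i=1,\dots,n,
\end{equation}
for some $\alpha\in\C^n$ and some polynomial $P$ of degree $\le k$ with $P(0)=0$. We fix such $\alpha$ and $P$. Note that $\la\beta,\alpha\ra=1/k$.

\begin{rem}\label{scope}
If $\ell=0$, then \eqref{H} amounts to non-degeneracy together with the hypotheses $(H_0)$ and $(H_1)$ of \cite{CS}. If $k=1$, it asks for a real $t$ with $t\ell_i>\Re p_i'(0)$ for all $i$. If $n=2$ and $\ell\ne0$, it always holds: take $\alpha_i=1/(k|\beta|)$ and observe that $\ell$ spans $\beta^\perp$.
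\end{rem}

A \emph{marked germ} is a pair $(F,\hat H)$, where $F$ is a germ of biholomorphism and $\hat H$ is a formal diffeomorphism with $F\circ\hat H=\hat H\circ N$.

We introduce coordinates in which $N$ is affine. Write $u=U^{-1/k}$, with $U$ on the Riemann surface of the logarithm. Let $q(U)$ be a primitive of $P(U^{-1/k})$, and set
\[
V=U+a\log U,\qquad y_i=U^{\alpha_i}z_i,\qquad w_i=e^{-\ell_iq}\,y_i .
\]
Then $y^\beta=w^\beta=1$, $XV=1$ and $Xw_i=0$, so $N$ reads $(V,w)\mapsto(V+1,\Lambda w)$. The functions
\[
V,\ \log w_2,\dots,\log w_m,\ w_{m+1},\dots,w_n
\]
are local coordinates. We write $z\oplus h$ for the point obtained from $z$ by adding $h\in\C^n$ to them. Put $\delta_i=0$ for $i\le m$ and $\delta_i=1$ for $i>m$, and let $b_i=\lambda_i^{\delta_i}$, $B=\operatorname{diag}(b_i)$. Then $N(z\oplus h)=N(z)\oplus Bh$. We measure $h$ at the point $z$ by
\[
|h|_z=\|\tilde h\|,\qquad\text{where }\ \tilde h_i=|b_i|^{q}\,h_i .
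\]
Finally, let $V^*=V+\Re q$ and, for $d\in\R$, $x_d=\Re(e^{-\ii d}V^*)$.

\begin{defi}\label{small}
Let $d\le d'<d+\pi$ and $x=\min(x_d,x_{d'})$. Set
\[
\mathcal D(R,K)=\{z:\ d'-\tfrac\pi2<\arg V^*<d+\tfrac\pi2,\ \ x>R,\ \ \|y\|<K\}.
\]
A map $\id\oplus h$ is \emph{$(d,d')$-small} if for every $K>1$ there is an $R$ such that $h$ is holomorphic on $\mathcal D(R,K)$ and $|h(z)|_z=O(1/x)$ there. If $d=d'$ we say \emph{$d$-small}. Identities between such maps are understood to hold on some $\mathcal D(R,K)$ for every $K$.
\end{defi}

Let $\mathcal Q$ be the set of $Q\in\N^n$ such that $u$ does not divide $z^Q$. A \emph{mode} is a triple $\gamma=(i,Q,\omega)$ with $1\le i\le n$, $Q\in\mathcal Q$, $\omega\in\C^*$ and $e^\omega=\lambda^Q/b_i$. We attach to it the vector function
\[
\ee_\gamma=w^Qe^{-\omega V}E_i,\qquad\text{which satisfies }\ \ee_\gamma\circ N=B\,\ee_\gamma .
\]
A direction $d\in\R$ is \emph{regular} if $\omega e^{\ii d}\notin\R$ for every mode. This excludes countably many directions. Since $(1,0,2\pi\ii)$ is a mode, it implies $\cos d\ne0$.

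\begin{thm}[Canonical sectorial normalization]\label{sect}
There is an integer $M_0$, depending only on the normal form, with the following property. Let $(F,\hat H)$ be a marked germ and let $J=\hat H+O(\|z\|^{M_0})$ be a holomorphic germ. For every regular $d$, there is a unique map $H_d$ such that $J^{-1}\circ H_d$ is $d$-small and $F\circ H_d=H_d\circ N$. It does not depend on $J$. If $d<d'<d+\pi$ are regular, then $H_d^{-1}\circ H_{d'}$ has a Fourier expansion
\[
H_d^{-1}\circ H_{d'}=\id\oplus\sum_{d<-\arg\omega<d'}c_\gamma\,\ee_\gamma,\qquad c_\gamma\in\C .
\]
\end{thm}

Fix regular directions $d_0<d_1<\dots<d_s=d_0+2k\pi$ with $d_{j+1}-d_j<\pi$. Let $\Gamma_j$ be the set of modes with $-\arg\omega\in(d_j,d_{j+1})$ modulo $2\pi$. The disjoint union $\Gamma$ of $\Gamma_0,\dots,\Gamma_{s-1}$ consists of $k$ copies of the set of modes. The coefficients of the \emph{Stokes maps} $S_j=H_{d_j}^{-1}\circ H_{d_{j+1}}$ form a family
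\[
c(F,\hat H)=(c_\gamma)_{\gamma\in\Gamma}.
\]

The formal centralizer $Z$ of $N$ is an $n$-dimensional group of convergent maps (Lemma \ref{formal}). The maps $\zeta:(V,w)\mapsto(V+\tau,t_1w_1,\dots,t_nw_n)$, with $\tau\in\C$, $t\in(\C^*)^n$ and $t^\beta=1$, form a subgroup $Z_0$ whose index divides $k$.

\begin{thm}[Holomorphic classification]\label{classif}
Let $(F,\hat H)$ and $(F',\hat H')$ be marked germs. No arithmetic condition is assumed on $\lambda$. The formal conjugacy $\hat H'\circ\hat H^{-1}$ converges if and only if $c(F,\hat H)=c(F',\hat H')$.

Hence $F$ and $F'$ are holomorphically conjugate if and only if $c(F',\hat H')=c(F,\hat H\circ\zeta)$ for some $\zeta\in Z$. For $\zeta\in Z_0$ one has
\begin{equation}\label{action}
c_\gamma(F,\hat H\circ\zeta)=t^Qt_i^{-\delta_i}e^{-\omega\tau}\,c_\gamma(F,\hat H).
\end{equation}
\end{thm}

Put $|\gamma|=|Q|+|\omega|$ and $\varepsilon_\gamma=|\omega|/|\gamma|$, and note that $\inf|\gamma|>0$. Let $\mathcal M$ be the vector space of families $c\in\C^\Gamma$ for which there is $A>0$ such that
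\begin{equation}\label{defM}
\sup_{\gamma\in\Gamma}\ |c_\gamma|\,A^{-|\gamma|}\,\varepsilon_\gamma^{-\la Q,\nu\ra-M}<\infty\qquad\text{for every }M\in\N .
\end{equation}
Our main result is the following.

\begin{thm}[Moduli space]\label{moduli}
\textup{(a)} For every $\lambda$, each element of $\mathcal M$ is the family of a marked germ.

\textup{(b)} Assume Brjuno's condition. Then $(F,\hat H)\mapsto c(F,\hat H)$ is a bijection from the holomorphic classes of marked germs onto $\mathcal M$, and $\mathcal M$ consists of all families such that, for some $A$,
\begin{equation}\label{growth}
|c_\gamma|\le A^{|Q|+|\omega|}\Big(\frac{|\omega|}{|Q|+|\omega|}\Big)^{\la Q,\nu\ra}\qquad(\gamma\in\Gamma).
\end{equation}
The holomorphic conjugacy classes of germs formally conjugate to $N$ thus correspond bijectively to the orbits of $Z$ in $\mathcal M$.
\end{thm}

\begin{cor}\label{dim2}
Let $n=2$.

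\textup{(a)} If an eigenvalue lies off the unit circle, then in every formal class of finite type the marked germs are classified by arbitrary families with $|c_\gamma|\le A^{|\omega|}$ for some $A$. For a resonant saddle, these are the $k$-tuples of maps $\Omega\setminus\{0\}\to\C^2$ of at most exponential growth, where $\Omega$ is the lattice $\{\omega:e^\omega\in\lambda_1^{\Z}\lambda_2^{\Z}\}$.

\textup{(b)} If $|\lambda_1|=|\lambda_2|=1$ and Brjuno's condition fails, then some marked germ has $c(F,\hat H)\notin\mathcal M$.
\end{cor}

\begin{cor}\label{flow}
Let $\mu\in\C^n$ satisfy $e^{\mu_i}=\lambda_i$ and $\la\beta,\mu\ra=0$, and let $Y=\sum\mu_iz_i\,\partial/\partial z_i+X$. The formal generator $\hat H_*Y$ of $F$ converges if and only if $c_\gamma=0$ whenever $\omega\ne\la Q,\mu\ra-\delta_i\mu_i$. The remaining coefficients therefore classify the vector fields formally conjugate to $Y$.
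\end{cor}

\begin{rem}
Two questions remain open. We prove nothing when \eqref{H} fails. When Brjuno's condition fails, the invariants are complete and their range contains $\mathcal M$, but we do not determine that range.
\end{rem}

\subsection{Notations}
We write $\ii=\sqrt{-1}$, $\|z\|=\max|z_i|$ and $E=\{u=0\}$. Let $\nu_-$ and $\nu_+$ be the least and the greatest of the $\nu_i$; then $\nu_-\le1/k$. We set $\sigma(M)=M\nu_--\nu_+-4$ and choose $M_0$ with $\sigma(M_0)\ge1$.

Throughout, $|U|$ is large and $\arg U$ is bounded. Since $q'(U)\to0$, the changes of variable between $U$, $V$ and $V^*$ have differentials tending to the identity, and $U\sim V\sim V^*$. Moreover $\Im V^*=\Im V$ and $|z_i|\asymp|y_i||U|^{-\nu_i}$.

The \emph{wide domain} $\mathcal W(R,\rho)$ is defined as $\mathcal D(R,K)$, with $\|y\|<K$ replaced by $|y_i|<\rho x^{\nu_i}$ for all $i$. A small map is \emph{wide} if $h$ is holomorphic, with $|h|_z=O(1/x)$, on some $\mathcal W(R,\rho)$.

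The monomials $w^Q$, $Q\in\mathcal Q$, are distinct characters of the compact group $\{t\in(S^1)^n:t^\beta=1\}$, and they span the polynomial functions on $\{w^\beta=1\}$. A holomorphic function on $\mathcal D(R,K)$ or $\mathcal W(R,\rho)$ thus has a Laurent expansion $\sum_{Q\in\mathcal Q}\varphi_Q(V)w^Q$. Its coefficients obey Cauchy's inequalities on each torus $\{|y_i|=t_i\}$, $t^\beta=1$, contained in the domain.

\section{Preparation}

The first lemma is a variant of the formal results of \cite{BZ,CS}.

\begin{lemma}\label{formal}
A germ of finite type is formally conjugate to a map \eqref{nf}. A germ tangent to $N$ to sufficiently high order is formally conjugate to $N$. The formal centralizer of $N$ consists of the maps $t\circ\exp(\tau X)$, where $\tau\in\C$ and $t$ is an invertible diagonal matrix with $p(t^\beta u)=p(u)$.
\end{lemma}

\begin{proof}
The Poincar\'e--Dulac normal form is $\Lambda\circ\exp\hat X$, with $\hat X=\sum g_i(u)z_i\,\partial/\partial z_i$, $g(0)=0$ and $\hat Xu\ne0$. Multiplying $z_1$ by a unit in $u$ induces an arbitrary formal change of $u$. By the formal classification of vector fields in one variable \cite{IY}, we may therefore assume $\hat Xu=-u^{k+1}/(k(1+au^k))$.

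Let $p$ be the $k$-jet of $(1+au^k)g$. Then $g-p/(1+au^k)$ is $O(u^{k+1})$ and orthogonal to $\beta$. So it equals $\hat X\psi$ for some $\psi\in u\C[[u]]^n$ with $\la\beta,\psi\ra=0$. In the coordinates $z_ie^{-\psi_i(u)}$ we obtain \eqref{nf}. If $g=p/(1+au^k)+O(u^{2k+1})$ from the start, the change of $u$ can be taken of the form $u+O(u^{k+2})$, and $k,a,p$ are unchanged.

Let $\zeta$ commute with $N$. By uniqueness of the Jordan decomposition, it commutes with $\Lambda$ and preserves $X$. Thus $\zeta=(z_i\zeta_i(u))_i$, and the map it induces on $u$ preserves $(Xu)\,\partial/\partial u$. After composing $\zeta$ with the flow of $X$, this map is $u\mapsto\xi u$ with $\xi^k=1$ \cite{IY}. Then
\[
(1+au^k)\,X\log\zeta_i=p_i(\xi u)-p_i(u).
\]
The left side is $O(u^{k+1})$ and the right side has degree $\le k$, so both vanish. The converse is immediate.
\end{proof}

The next lemma, and the proof of Theorem \ref{moduli}(b) which relies on it, are the only steps that need Brjuno's condition. Related statements appear in \cite{St15,Re,CS}.

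\begin{lemma}\label{brjuno}
Assume Brjuno's condition and let $(F,\hat H)$ be a marked germ. For every $M$ there is a holomorphic germ $J$ with $\hat H\equiv J$ modulo $u^M$.
\end{lemma}

\begin{proof}
Brjuno's condition implies
\begin{equation}\label{subexp}
\log(1/\varpi(l))=o(l).
\end{equation}
Fix $j\le m$. Let $z'$ denote the variables other than $z_j$, and $\Lambda'$ the corresponding block of $\Lambda$. Write $\hat H=\sum_l G_l(z')z_j^l$. A monomial not divisible by $u^M$ has degree $<M\beta_j$ in some $z_j$ with $j\le m$. So it suffices to show that every $G_l$ converges.

We have $F\circ G_0=G_0\circ\Lambda'$, and no monomial of degree $\ge2$ in $z'$ is resonant. P\"oschel's theorem \cite{Po} states that the formal solution of this equation converges when the divisors $\lambda^Q-\lambda_i$ ($Q_j=0$, $|Q|\ge2$, $1\le i\le n$) are nonzero and satisfy Brjuno's condition. So $G_0$ converges.

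After a holomorphic change of coordinates in the target, $G_0(z')=(z',0)$. Then $DF(z',0)$ is block triangular, with diagonal blocks $\Lambda'$ and $\lambda_je^{\varphi(z')}$, where $\varphi(0)=0$. By \eqref{subexp}, the equation $\psi\circ\Lambda'-\psi=\varphi$ has a convergent solution. Replacing the target coordinate $z_j$ by $z_je^{-\psi(z')}$, we may assume $\varphi=0$.

Suppose that $G_0,\dots,G_{l-1}$ converge. The coefficient of $z_j^l$ in $F\circ\hat H=\hat H\circ N$ shows that $\lambda_j^l\,G_l\circ\Lambda'-DF(z',0)\,G_l$ converges. We solve this triangular system one component at a time. Its divisors are the numbers $\lambda^{Q+lE_j}-\lambda_i$ with $Q_j=0$. Finitely many of them vanish, and the others are controlled by \eqref{subexp}. Hence $G_l$ converges.
\end{proof}

We now compare $\oplus$ with ordinary addition.

\begin{lemma}\label{dict}
\textup{(i)} There are holomorphic germs $\Phi_0,\dots,\Phi_n$ at $0\in\C\times\C^n$, with $\Phi_i(u,0)=1$, such that $z'=z\oplus h$ satisfies
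\[
u(z')=u\,\Phi_0(u,\tilde h),\qquad z'_i=U^{-\alpha_i}\,\Phi_i(u,\tilde h)\,(y_i+\delta_i\tilde h_i).
\]
For $i>m$, $\Phi_i$ is the ratio of the values of $U^{-\alpha_i}e^{\ell_iq}$ at $z'$ and at $z$.

\textup{(ii)} There are holomorphic germs $\mathcal R_i$ at $0\in\C^n\times\C^n$, with $\mathcal R_i(z,0)=0$, such that
\[
z+u^{k+1}v=z\oplus g,\qquad\text{where }\ \tilde g_i=U^{\delta_i\alpha_i}\,\mathcal R_i(z,v).
\]
\end{lemma}

\begin{proof}
(i) Adding $(0,h_2,\dots,h_n)$ multiplies $z_1,\dots,z_m$ by exponentials of linear forms in $h_2,\dots,h_m$, and adds $U^{-\alpha_i}\tilde h_i$ to $z_i$ for $i>m$. Adding $h_1E_1$ is the map $\exp(h_1X)$, which multiplies each $z_i$ by a holomorphic function of $(u,h_1)$.

(ii) Let $z'=z+u^{k+1}v$ and $u'=u(z')$. For $i\le m$ we have $z_i'/z_i=1+u^kz^{\beta-E_i}v_i$, so $u'/u-1$ is divisible by $u^k$. Hence
\[
\mathcal R_1:=V(z')-V(z)=u^{-k}\big((u'/u)^{-k}-1\big)-ak\log(u'/u)
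\]
is holomorphic in $(z,v)$. The point $z''=\exp(-\mathcal R_1X)(z')$ has the same $U$ as $z$. Take $\mathcal R_i=\log(z''_i/z_i)$ for $2\le i\le m$, and $\mathcal R_i=z''_i-z_i$ for $i>m$.
\end{proof}

For small $\|z\|$ and $|h|_z$, part (i) gives
\begin{equation}\label{dict1}
\|z\oplus h-z\|\le C|h|_z .
\end{equation}
When $\|y\|$ is bounded we have $\|z\|=O(|U|^{-\nu_-})$, and part (ii) gives
\begin{equation}\label{dict2}
z+O(\|z\|^{M_0})=z\oplus g\quad\text{with}\quad|g|_z=O(1/|U|).
\end{equation}

\begin{lemma}\label{group}
The $(d,d')$-small maps form a group, and the wide ones form a subgroup. The group of small maps contains every holomorphic germ $\id+O(\|z\|^{M_0})$ and is normalized by $Z_0$. It is unchanged when $2k\pi$ is added to $d$ and $d'$.
\end{lemma}

\begin{proof}
Fix a small $\epsilon>0$. For $R$ large and $z\in\mathcal D(R,K)$, the ball $\{z\oplus v:|v|_z\le\epsilon\}$ lies in $\mathcal D(R-1,2K)$. Likewise, for $z\in\mathcal W(R,\rho)$ it lies in $\mathcal W(R-1,2\rho)$. The norms attached to the points of this ball differ from $|\cdot|_z$ by a factor at most $2$. This gives stability under composition.

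If $\id\oplus h$ is small, Cauchy's inequalities show that $v\mapsto-h(z\oplus v)$ is a contraction of $\{|v|_z\le\epsilon/2\}$ for $x$ large. Its fixed point is holomorphic in $z$ and is $O(1/x)$. So every element has a right inverse, and we have a group.

The assertion on germs is \eqref{dict2}. An element of $Z_0$ changes $V$, $q$ and $\log|y_i|$ by bounded amounts, and is affine and diagonal in the coordinates that define $\oplus$. The same holds for $\log U\mapsto\log U+2k\pi\ii$. The last two assertions follow.
\end{proof}

\section{Sectorial normalization}

\subsection{Small maps commuting with the normal form}
Since $\Re\omega=\la Q,\ell\ra-\log|b_i|$, we have
\begin{equation}\label{size}
|\ee_\gamma|_z=|y^Q|\,e^{-\Re(\omega V^*)} .
\end{equation}

\begin{lemma}\label{fourier}
Let $d\le d'<d+\pi$ be regular, and let $\id\oplus\varphi$ be a $(d,d')$-small map commuting with $N$. Then $\varphi$ has a Fourier expansion $\sum c_\gamma\ee_\gamma$ over the modes with $d<-\arg\omega<d'$. In particular $\varphi=0$ if $d=d'$. If $t^\beta=1$ and $|\varphi|_z\le\epsilon$ on the set $\{V\in[V_0,V_0+1],\ |y_i|=t_i\}$, then
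\begin{equation}\label{cauchy}
|c_\gamma|\le\epsilon\,t^{-Q}\max_{[V_0,V_0+1]}e^{\Re(\omega V^*)} .
\end{equation}
\end{lemma}

\begin{proof}
The commutation reads $\varphi\circ N=B\varphi$. The coefficient $\varphi_{iQ}$ of $w^Q$ in $\varphi_i$ thus satisfies
\[
(\lambda^Q/b_i)\,\varphi_{iQ}(V+1)=\varphi_{iQ}(V)
\]
on a region $\{x>R\}$. This region is convex in the variable $V^*$, so its horizontal sections are intervals. After increasing $R$, we can write
\[
\varphi_{iQ}=\sum_{e^\omega=\lambda^Q/b_i}c_{i,Q,\omega}\,e^{-\omega V},\qquad c_{i,Q,\omega}=\int_{V_0}^{V_0+1}\varphi_{iQ}(V)e^{\omega V}dV,
\]
and the integral does not depend on $V_0$. Cauchy's inequality on the torus and \eqref{size} give \eqref{cauchy}, also for $\omega=0$.

Take $t=(1,\dots,1)$, so that $\epsilon=O(1/x)$. Letting $x\to\infty$ shows that the coefficient vanishes when $\omega=0$. If $\omega$ lies outside the closed convex cone spanned by $e^{-\ii d}$ and $e^{-\ii d'}$, then $\Re(\omega V^*)$ is not bounded below on $\{x>R\}$, and the coefficient vanishes again. The edges of the cone carry no mode, by regularity.
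\end{proof}

\subsection{A difference equation on a half-plane}
Fix a regular $d$ and a large $R$, and let
\[
\Pi=\{V:\ |\arg V^*-d|<\pi/2,\ x_d>R\}.
\]
This domain is foliated by the curves $L_x=\{x_d=x\}$, $x>R$. Since $\cos d\neq0$, they are smooth graphs over the whole imaginary axis, with slope bounded by a constant $C_0$, and $x_d$ is strictly monotone along horizontal lines. We orient $L_x$ upwards. For a function $G$ on $L_x$, put
\[
|G|_x=\sup|G|+\sup_{W\ne W'}\frac{|G(W)-G(W')|}{|W-W'|^{1/2}} .
\]
This norm is submultiplicative, and $|G|_x\le C(\sup|G|+\sup|G'|)$.

We use the Plemelj--Privalov theorem \cite[\S\S18--19]{Mu} in the following form. If $G$ is supported in an arc of $L_x$ of height at most $2$, the boundary values of its Cauchy integral, from either side, have norm at most $C|G|_x$. Here $C$ depends only on $C_0$.

\begin{lemma}\label{scalar}
Let $\theta\in[0,2\pi)$. Let $G$ be holomorphic on $\Pi$, with $|U^2G|_x$ locally bounded in $x$. There is a holomorphic function $\psi$ on $\Pi$, depending linearly on $G$, such that
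\[
e^{\ii\theta}\psi(V+1)-\psi(V)=G(V)\quad(V,V+1\in\Pi),\qquad|\psi|_x\le C|U^2G|_x\quad(x>R).
\]
The constant $C$ is independent of $\theta$, $x$ and $R$.
\end{lemma}

\begin{proof}
We use the classical kernel $\mathcal K(\xi)=e^{\ii\theta\xi}/(e^{2\pi\ii\xi}-1)$. It is bounded at any fixed distance from $\Z$, uniformly in $\theta$, and $\mathcal K(\xi-1)=e^{-\ii\theta}\mathcal K(\xi)$. For $V$ strictly between $L_x$ and $L_x+1$, set
\[
\psi(V)=\int_{L_x}G(W)\,\mathcal K(W-V)\,dW .
\]
By Cauchy's theorem this does not depend on the admissible $x$. So $\psi$ is holomorphic on $\Pi$.

Let $L$ and $L'$ be leaves passing just to the left and just to the right of $V$. Compute $\psi(V)$ with $L$ and $\psi(V+1)$ with $L'$. Then
\[
e^{\ii\theta}\psi(V+1)-\psi(V)=\Big(\int_{L'}-\int_L\Big)G(W)\,\mathcal K(W-V)\,dW=G(V).
\]

The restriction of $\psi$ to $L_x$ is the boundary value, from the right, of the integral over $L_x$. Write $\mathcal K(\xi)=1/(2\pi\ii\xi)+\mathcal K_1(\xi)$. On a fixed neighborhood of the cone $|\Re\xi|\le C_0|\Im\xi|$, the functions $\mathcal K_1$ and $\mathcal K_1'$ are bounded uniformly in $\theta$. So the contribution of $\mathcal K_1$ has norm at most $C\int_{L_x}|G||dW|\le C|U^2G|_x$.

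For the Cauchy kernel, decompose $G=\sum_{l\in\Z}\chi(\Im W-l)\,G$ by a smooth partition of unity, with $\chi$ supported in $[-1,1]$. The $l$-th piece has norm at most $C(1+l^2)^{-1}|U^2G|_x$. We apply the Plemelj--Privalov theorem to each piece and sum.
\end{proof}

\subsection{The linearized equation}
Let $\kappa=e^{-\ii d}/\cos d$ and $\tau_x(V)=\kappa V-x/\cos d$. Since $\Re\kappa=1$, we have
\begin{equation}\label{unimod}
\Re(\tau_x+q)=0\quad\text{on }L_x .
\end{equation}
The derivative of $\tau_x+q$ is bounded. Therefore $|e^{\pm\ell_i(\tau_x+q)}|_x\le C$.

Let $r(x)\in(1,\infty)^n$ depend continuously on $x>R$. For a series $\varphi=\sum_{Q\in\mathcal Q}\varphi_Q(V)w^Q$ with coefficients holomorphic on $\Pi$, set
\[
\|\varphi\|_x=\sum_{Q\in\mathcal Q}\big|\varphi_Q\,e^{\la Q,\ell\ra\tau_x}\big|_x\ r(x)^Q .
\]
Let $\mathcal A$ be the Banach space of series with $\sup_x\|\varphi\|_x<\infty$. Subtracting a positive multiple of $\beta$ from $Q$ preserves $\la Q,\ell\ra$ and decreases $r^Q$. So each $\|\cdot\|_x$ is submultiplicative, and $\mathcal A$ is a Banach algebra. By \eqref{unimod}, an element of $\mathcal A$ defines a holomorphic function on $\{V\in\Pi,\ |y_i|<r_i(x_d)\}$, bounded over $L_x$ by $\|\varphi\|_x$. We also have
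\begin{equation}\label{gens}
\|y_i\|_x\le Cr_i(x),\qquad\|U^{-\xi}\|_x\le C_\xi\,x^{-\Re\xi}\quad(\Re\xi\ge0).
\end{equation}

\begin{lemma}\label{linear}
There is a linear map $g\mapsto h=\mathcal Sg$, defined when $U^2\tilde g\in\mathcal A^n$, such that
\[
B^{-1}h\circ N-h=g,\qquad\|\tilde h\|_x\le C\|U^2\tilde g\|_x .
\]
The constant $C$ is independent of $x$, $R$ and $r$.
\end{lemma}

\begin{proof}
With $\mu=\lambda^Q/b_i$, the equation is $\mu h_{iQ}(V+1)-h_{iQ}(V)=g_{iQ}(V)$. Put $\psi=|\mu|^{\kappa V}h_{iQ}$ and $G=|\mu|^{\kappa V}g_{iQ}$. Since $\Re\kappa=1$, the number $\mu|\mu|^{-\kappa}$ has modulus $1$, and we obtain the equation of Lemma \ref{scalar}. Its solution satisfies
\[
\big||\mu|^{\tau_x}h_{iQ}\big|_x\le C\,\big|U^2|\mu|^{\tau_x}g_{iQ}\big|_x ,
\]
with $C$ independent of $Q$. Now $e^{\la Q,\ell\ra\tau_x}\tilde h_{iQ}=|b_i|^{\tau_x+q}\,|\mu|^{\tau_x}h_{iQ}$, and likewise for $g$. The factors $|b_i|^{\pm(\tau_x+q)}$ have bounded norm. It remains to multiply by $r(x)^Q$ and sum over $Q$.
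\end{proof}

\subsection{Sectorial conjugacy}

\begin{prop}\label{nonlinear}
Let $F=N\circ(\id+f)$ with $f=O(\|z\|^M)$ and $M\ge M_0$. There is a $d$-small map $H=\id\oplus h$ such that $F\circ H=H\circ N$ and $|h|_z=O(x_d^{-\sigma(M)})$. If $f$ is divisible by $u^M$, then $H$ is wide.
\end{prop}

\begin{proof}
By Lemma \ref{dict}(ii), $z+f(z)=z\oplus g(z)$. The conjugacy equation becomes
\[
B^{-1}h\circ N-h=g_h,\qquad g_h(z):=g(z\oplus h(z)).
\]
We solve $h=\mathcal Sg_h$. In the general case take $r_i(x)=K$. If $u^M$ divides $f$, take also $r_i(x)=\rho x^{\nu_i}$, with $\rho$ small. In both cases $R$ is then chosen large.

\textbf{Estimate of the nonlinear term.} Let $\tilde h$ lie in the ball of $\mathcal A^n$ of a small fixed radius $\epsilon$, and put $z'=z\oplus h$. Elements of $\mathcal A$ of small norm can be substituted into convergent power series. Lemma \ref{dict}(i) and \eqref{gens} show that $z'_i\in\mathcal A$, with
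\[
\|U^{\alpha_i}z_i'\|_x\le Cr_i(x),\qquad\|z'_i\|_x\le Cr_i(x)\,x^{-\nu_i}.
\]
The last quantity is as small as we wish in both cases. Moreover, by Lemma \ref{dict},
\[
(\tilde g_h)_i=\big(U^{\alpha_i}/\Phi_i\big)^{\delta_i}\,\mathcal R_i(z',v),\qquad v=(u\Phi_0)^{-k-1}f(z').
\]
In the general case, write $f=\sum_{|Q|=M}z^Qf_Q$. Each term of $f(z')$ is then $U^{-\la Q,\alpha\ra}$ times an element of bounded norm. In the second case, $f(z')$ is $U^{-M/k}$ times an element of bounded norm. Both $\la Q,\alpha\ra$ and $M/k$ have real part at least $M\nu_-$.

Since $u^{-k-1}=U^{1+1/k}$, we get from \eqref{gens} that $v$ and $U^{2+\delta_i\alpha_i}v$ have norm $O(x^{-\sigma(M)})$. As $\mathcal R_i(z,0)=0$, it follows that
\[
\|U^2\tilde g_h\|_x\le Cx^{-\sigma(M)},
\]
with $C$ independent of $\tilde h$ and $R$.

\textbf{The fixed point.} By Lemma \ref{linear}, $\tilde h\mapsto\widetilde{\mathcal Sg_h}$ is a holomorphic map from the ball of radius $\epsilon$ to the ball of radius $C/R$. By Cauchy's inequalities, for $R$ large it is a contraction of the closed ball of radius $\epsilon/2$. Its fixed point satisfies $\|\tilde h\|_x\le Cx^{-\sigma(M)}$. The equation holds coefficient by coefficient, hence wherever $z$ and $N(z)$ both lie in the domain.

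The successive approximations starting from $h=0$ do not depend on $r$ or $R$, except through their domains. So the solutions obtained for the various choices of $r$ agree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sect}]
Let $J=\hat H+O(\|z\|^M)$ with $M\ge M_0$. Then $J^{-1}\circ F\circ J=N+O(\|z\|^M)$. Proposition \ref{nonlinear} provides a map $H$, and we set $H_d=J\circ H$. By Lemma \ref{group}, the requirement that $J^{-1}\circ H_d$ be $d$-small does not depend on $J$. Two solutions differ by a $d$-small map commuting with $N$, which is the identity by Lemma \ref{fourier}. Finally, $H_d^{-1}\circ H_{d'}$ is $(d,d')$-small and commutes with $N$, so Lemma \ref{fourier} gives its expansion.
\end{proof}

The proof also shows that $H_d$ is asymptotic to $\hat H$. Indeed, by \eqref{dict1}, if $J=\hat H+O(\|z\|^M)$ and $\eta>0$, then
\begin{equation}\label{asymp}
H_d(z)=J(z)+O(|U|^{-\sigma(M)})\qquad\text{for }\ \|y\|<K,\quad|\arg U-d|\le\tfrac\pi2-\eta .
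\end{equation}
By uniqueness and Lemma \ref{group}, $H_{d+2k\pi}=H_d$.

\section{Holomorphic classification}

We extend the directions by $d_{j+s}=d_j+2k\pi$, so that $S_{j+s}=S_j$. Put $\vartheta_j=(d_j+d_{j+1})/2$ and, for a small $\eta>0$,
\[
\Delta_j(\eta)=\{z:\ \vartheta_{j-1}-\eta<\arg U<\vartheta_j+\eta\}.
\]
These sets cover a neighborhood of $0$ minus $E$. They overlap only near the directions $\vartheta_j$, where $x_{d_j}$ and $x_{d_{j+1}}$ are both comparable to $|U|$.

\subsection{Proof of Theorem \ref{classif}}
Suppose that $\Theta=\hat H'\circ\hat H^{-1}$ converges. By uniqueness, $H_d'=\Theta\circ H_d$, so the Stokes maps coincide. In the same way, for $\zeta\in Z_0$, the normalizations of $(F,\hat H\circ\zeta)$ are the maps $H_d\circ\zeta$. Its Stokes maps are $\zeta^{-1}\circ S_j\circ\zeta$, which gives \eqref{action}.

Conversely, suppose that $c(F,\hat H)=c(F',\hat H')$, that is, $S_j=S'_j$ for all $j$. After polynomial changes of coordinates, $\hat H$ and $\hat H'$ are of the form $\id+O(\|z\|^{M_0})$. The maps $H'_{d_j}\circ H_{d_j}^{-1}$ are then $d_j$-small, and consecutive ones coincide on the overlaps. For small $\epsilon$, they glue into a holomorphic map $\Theta$ on
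\[
\mathcal U=\{z:\ 0<|u|<\epsilon,\ \ |z_i|<2|u|^{k\nu_i}\ \text{for all }i\}.
\]
This is a connected Reinhardt domain, so $\Theta$ has a Laurent expansion $\sum_{Q\in\Z^n}\Theta_Qz^Q$ on it. Since $\la\beta,\nu\ra=1/k$, the domain $\mathcal U$ contains the tori $\{|z_i|=t^{\nu_i}\}$ for all small $t>0$. On these tori $|U|=1/t$.

Let $J$ and $J'$ be the Taylor polynomials of degree $M$ of $\hat H$ and $\hat H'$. By \eqref{asymp}, $\Theta=J'\circ J^{-1}+O(|U|^{-\sigma(M)})$. Cauchy's inequality on the tori gives
\[
\|\Theta_Q-(J'\circ J^{-1})_Q\|\le C\,t^{\sigma(M)-\la Q,\nu\ra}.
\]
Given $Q$, choose $M$ large and let $t\to0$. We find that $\Theta_Q$ is the coefficient of $z^Q$ in $\hat H'\circ\hat H^{-1}$, and in particular that it vanishes for $Q\notin\N^n$. The power series $\hat H'\circ\hat H^{-1}$ thus converges on a torus of positive radii, hence on a polydisc.

Finally, the formal conjugacies from $F$ to $F'$ are the maps $\hat H'\circ(\hat H\circ\zeta)^{-1}$, $\zeta\in Z$. This proves the criterion for conjugacy. \qed

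\subsection{Realization}
We prove Theorem \ref{moduli}(a). Let $c\in\mathcal M$, and define
\[
\varphi_j=\sum_{\gamma\in\Gamma_j}c_\gamma\ee_\gamma,\qquad S_j=\id\oplus\varphi_j\quad(0\le j<s),\qquad S_{j+s}=S_j .
\]

\textbf{Convergence on a wide domain.} Let $x=\min(x_{d_j},x_{d_{j+1}})$ and $\gamma\in\Gamma_j$. We have $\omega=\omega_1e^{-\ii d_j}+\omega_2e^{-\ii d_{j+1}}$ with $\omega_1,\omega_2>0$, so $\Re(\omega V^*)\ge|\omega|x$. Put $t=\varepsilon_\gamma x$, so that $|\omega|x=|\gamma|t$. By \eqref{size} and \eqref{defM}, on $\mathcal W(R,\rho)$,
\[
x^M|c_\gamma\ee_\gamma|_z\le C_M\,A^{|\gamma|}\rho^{|Q|}\,t^{\la Q,\nu\ra+M}e^{-|\gamma|t}.
\]
Now $t^{\la Q,\nu\ra}e^{-|\gamma|t/4}\le A_1^{|Q|}$, where $A_1=\sup_{t>0}\max(1,t)^{\nu_+}e^{-t/4}$. Also $t^Me^{-|\gamma|t/4}$ is bounded, since $\inf|\gamma|>0$. Therefore
\[
x^M|c_\gamma\ee_\gamma|_z\le C'_M\,(AA_1\rho)^{|Q|}\,(Ae^{-R/2})^{|\omega|}.
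\]
For fixed $(i,Q)$, the frequency $\omega$ runs over a coset of $2\pi\ii\Z$. So the right side is summable for $\rho$ small and $R$ large, independently of $M$. Hence $S_j$ is wide and $(d_j,d_{j+1})$-small, it commutes with $N$, and $|\varphi_j|_z=O(x^{-M})$ for every $M$.

For $\rho'$ and $\eta$ small, the sets $\{\|z\|<\rho',\ |\arg U-\vartheta_j|<4\eta\}$, $0\le j<s$, are disjoint, and each lies in the corresponding wide domain. By \eqref{dict1}, $S_j-\id=O(|u|^M)$ there, for every $M$. Cauchy's inequalities on balls of radius comparable to $|u|$ give the same estimate for all derivatives, near $0$ and for $|\arg U-\vartheta_j|\le3\eta$.

\textbf{Gluing.} Let $\chi$ be a smooth function, equal to $1$ on $[-2\eta,2\eta]$ and supported in $(-3\eta,3\eta)$. Set
\[
\Psi_{j+1}=\id+\chi(\arg U-\vartheta_j)\,(S_j-\id),
\]
extended by the identity. This is a germ of $C^\infty$ diffeomorphism at $0$, infinitely tangent to the identity along $E$. For $|\arg U-\vartheta_j|\le2\eta$ we have $\Psi_j=\id$ and $\Psi_{j+1}=S_j$. The maps $\Psi_j^{\pm1}$ and $N$ change $\arg U$ by $o(1)$ as $z\to0$.

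It follows that the sets $\Psi_j(\Delta_j(\eta))$ cover a neighborhood of $0$ minus $E$. The images under $\Psi_j$ of the standard complex structure agree on their overlaps. They define a complex structure $\mathcal I$ off $E$, which is infinitely tangent to the standard one along $E$. So $\mathcal I$ extends smoothly across $E$, and the extension is integrable by continuity.

By the Newlander--Nirenberg theorem \cite{NN}, there is a germ of $C^\infty$ diffeomorphism $\phi$ of $(\C^n,0)$ carrying $\mathcal I$ to the standard structure. Since $\bar\partial\phi$ is flat along $E$, the Taylor series $\hat H$ of $\phi$ at $0$ is a formal diffeomorphism in $z$ alone.

Because $S_j$ commutes with $N$, the maps $\Psi_j\circ N\circ\Psi_j^{-1}$, restricted to $\Psi_j(\Delta_j(\eta/2))$, agree on overlaps. They define a smooth germ $G$, infinitely tangent to $N$ along $E$. It preserves $\mathcal I$ off $E$, hence everywhere. Thus $F=\phi\circ G\circ\phi^{-1}$ is a germ of biholomorphism and $F\circ\hat H=\hat H\circ N$. The maps $H_j=\phi\circ\Psi_j$ are holomorphic on $\Delta_j(\eta)$ and asymptotic to $\hat H$, and they satisfy
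\[
F\circ H_j=H_j\circ N,\qquad H_{j+1}=H_j\circ S_j .
\]

\textbf{Identification of the invariants.} It remains to show that $H_j$ extends to the canonical normalization $H_{d_j}$ of $(F,\hat H)$. Composing $\phi$ with a polynomial map, we may assume $\hat H=\id+O(\|z\|^{M_0})$. By \eqref{dict2}, $H_l=\id\oplus O(1/|U|)$ on $\Delta_l(\eta)\cap\{\|y\|<K\}$.

Consider the domain $\mathcal D(R,K)$ of the direction $d_j$. On its intersection with $\Delta_l(\eta/2)$, we extend $H_j$ by
\[
H_l\circ(S_j\circ\dots\circ S_{l-1})^{-1}\quad\text{if }l>j,\qquad H_l\circ S_l\circ\dots\circ S_{j-1}\quad\text{if }l<j .
\]
These maps are defined for $R$ large. Indeed, if $j<j'\le l$, then on this intersection
\[
-\tfrac12(d_l-d_{l-1})-\eta\le\arg V^*-d_{j'}\le\tfrac\pi2-(d_{j'}-d_j),
\]
so $x_{d_{j'}}$ is comparable to $|U|$. The case $l<j$ is symmetric. Each factor is therefore of the form $\id\oplus O(1/x_{d_j})$.

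The pieces agree on their overlaps, and each conjugates $N$ to $F$. So they define a $d_j$-small solution of $F\circ H=H\circ N$, which is $H_{d_j}$ by uniqueness. The Stokes maps of $(F,\hat H)$ are thus the $S_j$, and $c(F,\hat H)=c$. \qed

\begin{rem}\label{onE}
Since $\mathcal I$ is standard at the points of $E$, the restriction of $\phi$ to $\{z_1=0\}$ is holomorphic. By Theorem \ref{classif}, for every marked germ with $c(F,\hat H)\in\mathcal M$, the restriction of $\hat H$ to $\{z_1=0\}$ converges.
\end{rem}

\subsection{Growth of the invariants}
We prove Theorem \ref{moduli}(b). Assume Brjuno's condition. For any mode, $e^\omega-1=(\lambda^{Q'}-\lambda_i)/\lambda_i$ with $Q'=Q+(1-\delta_i)E_i+2\beta$. This number is nonzero, and comparable to $\omega$, when $|\omega|\le1$. So \eqref{subexp} gives
\[
\varepsilon_\gamma^{-M}\le C_M\,e^{|\gamma|}\qquad\text{for every }M .
\]
Conditions \eqref{defM} and \eqref{growth} are therefore equivalent. By Theorem \ref{classif} and part (a), it suffices to prove that every marked germ satisfies
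\begin{equation}\label{goal}
|c_\gamma|\le A^{|\gamma|}\,\varepsilon_\gamma^{\la Q,\nu\ra-1}.
\end{equation}

Take $J$ from Lemma \ref{brjuno}, with $M=M_0$. Then $J^{-1}\circ\hat H\equiv\id$ modulo $u^{M_0}$. Since $u$ divides $u\circ N$, we get $J^{-1}\circ F\circ J\equiv N$ modulo $u^{M_0}$. By Proposition \ref{nonlinear}, the maps $J^{-1}\circ H_d$ are wide. By Lemma \ref{group}, so is $S_j=\id\oplus\varphi_j$.

For $T$ large, define $V_0$ by $V_0^*=Te^{\ii\vartheta_j}$. On $[V_0,V_0+1]$ we have $x\asymp T$ and $|V^*|\le2T$. So there are $\rho\le1$ and $T_0\ge\rho^{-k|\beta|}$ such that, for $T\ge T_0$,
\[
|\varphi_j|_z\le1\qquad\text{when }\ V\in[V_0,V_0+1]\ \text{ and }\ |y_l|\le\rho T^{\nu_l}\ \text{ for all }l .
\]
Let $\gamma=(i,Q,\omega)\in\Gamma_j$. Choose $l_0\le m$ with $Q_{l_0}<\beta_{l_0}$, and take the radii
\[
t_l=\rho T^{\nu_l}\quad(l\ne l_0),\qquad t_{l_0}=\rho T^{\nu_{l_0}}\big(\rho^{|\beta|}T^{1/k}\big)^{-1/\beta_{l_0}} .
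\]
A similar choice of torus is made in \cite{CS}. We have $t^\beta=1$, $t_l\le\rho T^{\nu_l}$ for all $l$, and $t^Q\ge\rho^{|Q|}T^{\la Q,\nu\ra-1}$. By \eqref{cauchy},
\[
|c_\gamma|\le\rho^{-|Q|}\,T^{1-\la Q,\nu\ra}\,e^{2|\omega|T}.
\]
The choice $T=T_0/\varepsilon_\gamma$ gives $|\omega|T=T_0|\gamma|$, and \eqref{goal} follows. \qed

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary \ref{dim2}]
(a) Condition \eqref{H} holds by Remark \ref{scope}. If $m=2$, then $\ell_1\ell_2\ne0$, and every $Q\in\mathcal Q$ has $Q_1<\beta_1$ or $Q_2<\beta_2$. If $m=1$, then $\ell_2\ne0$ and $Q_1<\beta_1$. In both cases $|\la Q,\ell\ra|\ge|Q|/C-C$ on $\mathcal Q$. So the nonzero divisors and the numbers $\varepsilon_\gamma$ are bounded below. Theorem \ref{moduli}(b) applies, and \eqref{growth} reduces to exponential growth in $|\omega|$.

For a saddle we have $b_1=b_2=1$. The map $Q\mapsto\lambda^Q$ is a bijection from $\mathcal Q\simeq\Z^2/\Z\beta$ onto the infinite discrete group $\lambda_1^\Z\lambda_2^\Z$. So the modes are the pairs $(i,\omega)$ with $\omega\in\Omega\setminus\{0\}$.

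(b) By 1-resonance, $\lambda_2$ is not a root of unity. Moreover $(\lambda^Q/\lambda_i)^{\beta_1}=\lambda_2^l$ for an integer $l$ with $|l|\le C|Q|$. If $\lambda_2$ satisfied the one-dimensional Brjuno condition, $\lambda$ would therefore satisfy Brjuno's condition. So it does not, and by Yoccoz's theorem \cite{Yo} some germ $\lambda_2z_2+\varphi(z_2)$, $\varphi=O(z_2^2)$, is not linearizable.

After a polynomial conjugacy, $\varphi$ vanishes to an order as high as we wish. By Lemma \ref{formal}, $F=N+(0,\varphi(z_2))$ then has a marking $\hat H$ tangent to the identity. The series $\hat H(0,z_2)$ is the unique formal solution of $F(G(z_2))=G(\lambda_2z_2)$ with linear part $(0,z_2)$. So it is given by the divergent linearization of $\lambda_2z_2+\varphi(z_2)$. By Remark \ref{onE}, $c(F,\hat H)\notin\mathcal M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{flow}]
The flow $\zeta_\tau$ of $Y$ is $(V,w)\mapsto(V+\tau,(e^{\tau\mu_i}w_i)_i)$. It lies in $Z_0$, and $\zeta_1=N$. By Theorem \ref{classif} and \eqref{action}, the stated condition holds if and only if $F_\tau=\hat H\circ\zeta_\tau\circ\hat H^{-1}$ converges for every $\tau\in\C$. This is clearly the case when $\hat H_*Y$ converges.

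Conversely, suppose that every $F_\tau$ converges. Its Taylor coefficients are entire functions of $\tau$. By Baire's theorem, there is a disc of values of $\tau$ on which the coefficient of $z^Q$ is bounded by $C^{|Q|}$ for all $Q$. On that disc, $\partial_\tau F_\tau=(\hat H_*Y)\circ F_\tau$ converges, and hence so does $\hat H_*Y$.
\end{proof}

\end{document}
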